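\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bY}{\mathbf Y}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\SU}{\mathrm{SU}}\newcommand{\CLF}{\mathrm{CLF}}
\newcommand{\MIN}{\mathrm{MIN}}\newcommand{\tr}{\operatorname{tr}}\newcommand{\Nm}{\mathrm N}
\newcommand{\adj}{\operatorname{adj}}\newcommand{\fr}[1]{\mathfrak{#1}}\newcommand{\cl}[1]{\mathcal{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmspecial}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}

\title[Conjugacy Length in Higher-Rank Lattices]{The Conjugacy Length Function of an Irreducible Higher-Rank Lattice is Exponential}
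\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected real semisimple Lie group of rank at least two, with trivial centre and no compact factors. We prove that every irreducible lattice in $G$ has exponential conjugacy length function. In particular this holds for $\SL_n(\Z)$ when $n\geq3$, and the exponential upper bound for $\mathrm{CAT}(0)$ groups is sharp. If the conjugator may be taken from $G$, then one linear bound holds for all pairs of elements of the lattice.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

This paper determines how long a conjugator may have to be in a lattice of higher rank. Let $\Gamma$ be a finitely generated group with word length $|\cdot|$. Its \emph{conjugacy length function} $\CLF_\Gamma(r)$ is the least number such that any conjugate $a,b\in\Gamma$ with $|a|+|b|\le r$ have a conjugator of at most that length. It is linear for hyperbolic groups \cite{BH} and mapping class groups \cite{Tao}, and at most exponential for $\mathrm{CAT}(0)$ groups \cite{BH}. Bridson and Riley constructed finitely presented groups for which it is exponential \cite{BR}. See \cite{BRS} for a recent survey.

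Throughout, $G$ is a connected real semisimple Lie group with trivial centre and no compact factors. Its symmetric space has metric $d$ and basepoint $o$.

\subsection*{Conjugators in the lattice}
Grunewald and Segal showed that conjugacy is decidable in arithmetic groups \cite{GS}. The study of conjugacy length in higher-rank lattices was begun by Sale \cite{Sale}. He found conjugators of linear length in the ambient group $G$ for two classes of elements, and asked how far these are from conjugators in the lattice. He also recorded the question of whether a $\mathrm{CAT}(0)$ group can have exponential, or even superlinear, conjugacy length. Our main result addresses both.

\begin{thmspecial}\label{main}
Let $\Gamma$ be an irreducible lattice in $G$, where $\mathrm{rank}_\R G\geq2$. There are constants $c,C>0$ such that, for all large $r$,
$$e^{cr}\le \CLF_\Gamma(r)\le e^{Cr}.$$
\end{thmspecial}

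A cocompact irreducible lattice in $\mathrm{PSL}_2(\R)^2$ is therefore a $\mathrm{CAT}(0)$ group with exponential conjugacy length. It is quasi-isometric to a product of two surface groups, whose conjugacy length is linear. The upper bound in Theorem \ref{main} is known when $\Gamma$ is cocompact \cite{BH}. We know of no earlier proof of it for non-uniform lattices, and of no earlier superlinear lower bound for any of these groups.

\subsection*{Conjugators in the Lie group}
The results for lattices in \cite[Theorems 2 and 4]{Sale} cover real hyperbolic elements, with a constant depending on the slope, and unipotent elements with non-zero simple entries in split groups. For the lattices of Theorem \ref{main}, all these restrictions can be removed.

\begin{thmspecial}\label{ambient}
Let $\Gamma$ be as in Theorem \ref{main}. There is a constant $L$ such that any $a,b\in\Gamma$ which are conjugate in $G$ have a conjugator $g\in G$ with $d(o,go)\le L(|a|+|b|)$.
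\end{thmspecial}

Outside a lattice the slope matters, but only through an additive term. As in \cite{Sale}, call $a\in G$ \emph{real hyperbolic} if it translates a geodesic and all geodesics parallel to it. Let $\exp H$ be the transvection which agrees with $a$ on such a geodesic. Let $\epsilon(a)$ be the minimum of $1$ and the absolute values of the non-zero eigenvalues of $\mathrm{ad}\,H$.

\begin{thmspecial}\label{hyperbolic}
There is a constant $L$, depending only on $G$, such that conjugate real hyperbolic elements $a,b\in G$ have a conjugator $g$ with
$$d(o,go)\le L\big(1+d(o,ao)+d(o,bo)+\log(1/\epsilon(a))\big).$$
\end{thmspecial}

Once the translation length is large in terms of the slope, this gives the linear bound of \cite[Theorem 1]{Sale} with a coefficient independent of the slope. The order of the last term is optimal.

\subsection*{The method}
For the upper bound in Theorem \ref{main} we find a path in a centraliser which does not go deep into the cusps, and then apply the pigeonhole argument used for $\mathrm{CAT}(0)$ groups. The path comes from a gradient flow modelled on Gelander's \cite{Gel}. Related diameter estimates were proved by spectral methods in \cite{MST}.

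For the lower bound we need a torus containing two units. One is small and is singular modulo a large prime power. The other has large order modulo that prime power. In most cases both can be written down, using a unitary version of the classical polynomials $x(x-a)(x-b)-1$. Dang, Gargava and Li \cite{DGL} use congruences on the parameters of such polynomials to control the unit groups of suborders, in their work on shapes of periodic tori.

In types $A_1$ and ${}^2\!A_2$ we can write down only the first unit. We show by a $2$--descent that some other unit is a non-square modulo a prime $q\equiv1\pmod{2^k}$. In type $A_1$ this uses genus theory and a sieve. In type ${}^2\!A_2$ it uses Bhargava's averaging method \cite{Bha}. That count is a twisted analogue, over number fields, of the one made by Shankar, Siad and Swaminathan for unit-monogenised cubic fields \cite{SSS}. Our treatment of the reducible orbits borrows from \cite{BSW}.

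The pairs which we construct are semisimple, which suggests the following.

\begin{question}
Is conjugacy length in $\Gamma$ linear on unipotent elements?
\end{question}

Section \ref{sec:prelim} collects background. Theorems \ref{ambient} and \ref{hyperbolic} are proved in Section \ref{sec:G}, and the upper bound of Theorem \ref{main} in Section \ref{sec:upper}. Section \ref{sec:criterion} reduces the lower bound to a problem about units, which is solved in Sections \ref{sec:family}--\ref{sec:A2}.

\section{Preliminaries}\label{sec:prelim}

Implied constants may depend on $G$, on $\Gamma$, and on choices made once and for all. Standard facts about algebraic groups over number fields can be found in \cite{PR}.

\subsection{Lattices and reduction theory}
Let $\Gamma$ be as in Theorem \ref{main}. By the arithmeticity theorem \cite{Mar} there is an adjoint $\Q$--simple group $\bG\le\SL_N$ with $\bG(\R)^\circ=G\times G_c$ and $G_c$ compact, such that projection identifies a finite-index subgroup of $\bG(\Z)$ with $\Gamma$. We need not shrink $\Gamma$ for this: as $\bG$ is adjoint, all of $\Gamma$ lifts to $\bG(\Q)$, where it preserves a lattice in $\Q^N$.

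Put $\ell(g)=1+\log\|g\|$ for $g\in\SL_N(\R)$. Then $\ell(g^{-1})\asymp\ell(g)$, and $\ell(g)\asymp1+d(o,go)$ on $\bG(\R)^\circ$. By \cite{LMR}, $\ell(\gamma)\asymp1+|\gamma|$ on $\Gamma$. The proof of Theorem \ref{main} makes no further use of adjointness, so it applies equally to groups such as $\SL_n(\Z)$.

Let $\mathbf L\le\SL_N$ be a connected semisimple $\Q$--group and let $\Lambda$ have finite index in $\mathbf L(\Z)$. Reduction theory writes each $g\in\mathbf L(\R)$ as
\begin{equation}\label{siegel}
g=\omega_0\,a\,c\,\delta .
\end{equation}
Here $\omega_0$ lies in a fixed compact set, $c$ in a fixed finite subset of $\mathbf L(\Q)$, and $\delta\in\Lambda$. The element $a$ lies in the identity component of the real points of a maximal $\Q$--split torus, and $\beta(a)\le1$ for every simple root $\beta$.

\begin{lemma}\label{reduce}
Let $g\in\mathbf L(\R)$ and $r\geq1$. Suppose that either
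\begin{enumerate}
\item every non-zero vector of $g\Z^N$ has length at least $e^{-r}$; or
\item $\ell(g\gamma g^{-1})\le r$ for some $\gamma\in\Lambda$ lying in no proper parabolic $\Q$--subgroup.
\end{enumerate}
Then $g=\omega\delta$ with $\delta\in\Lambda$ and $\ell(\omega)\ll r$.
\end{lemma}

\begin{proof}
We bound $a$ in \eqref{siegel}. Each weight space of the split torus contains a fixed non-zero vector of $c\Z^N$. So in case (1) every eigenvalue of $a$ is $\gg e^{-r}$, which suffices since $\det a=1$.

In case (2), $\gamma'=c\delta\gamma(c\delta)^{-1}$ has bounded denominators. Fix a simple root $\beta$, and let $w$ span the top exterior power of the nilradical of the corresponding maximal parabolic subalgebra. As $\gamma'$ does not fix the line of $w$, the vector $\gamma'w$ has a component of size $\gg1$ in a lower weight space. Passing to $a\gamma'a^{-1}w$ multiplies this component by at least $\beta(a)^{-1}$. Hence $\beta(a)\geq e^{-O(r)}$.
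\end{proof}

\subsection{Small algebraic points}
Call a tuple of real algebraic numbers \emph{$r$--small} if its entries have degree $O(1)$ and logarithmic height $O(r)$. Its non-zero entries then have absolute value $e^{O(r)}$, bounded on both sides.

\begin{lemma}\label{small}
Suppose a subset of $\R^m$ is defined by a fixed first-order formula with $r$--small parameters. Then each of its connected components contains an $r$--small point.
\end{lemma}

\begin{proof}
Treat the parameters as the first variables, and take a cylindrical decomposition over $\Q$ adapted to the formula \cite[Chapter 5]{BPR}. Specialising the parameters partitions our set into connected cells. A point of any cell is found one coordinate at a time, by taking real roots of fixed polynomials evaluated at the earlier coordinates, taking midpoints, and adding $\pm1$. A bounded number of these operations preserves $r$--smallness.
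\end{proof}

\subsection{Rational points on homogeneous spaces}
Let $\bH$ be a simply connected semisimple group over a number field $F$. Let $\bY$ be a homogeneous space of $\bH$ with connected reductive geometric stabilisers. The connected centre of a stabiliser has a natural $F$--structure. Say that $\bY$ is \emph{elliptic} at a finite place $v$ if this torus is anisotropic over $F_v$.

\begin{thm}[Borovoi, Kottwitz]\label{hasse}
Suppose $\bY$ is elliptic at $v_0$. Then $\bY(F_{v_0})\neq\emptyset$. For every adelic point $(y_v)$ of $\bY$ there is $y\in\bY(F)$ with $y\in\bH(F_v)y_v$ for all $v\neq v_0$.
\end{thm}

\begin{proof}
The local statement, and the existence of some rational point given an adelic one, are in \cite[\S7]{Bor}. Let $I$ be the stabiliser of this point. By \cite[Theorem 1.2 and Proposition 2.6]{Kot}, the map $H^1(F,I)\to\bigoplus_{v\neq v_0}H^1(F_v,I)$ is onto. Lift the classes of the $y_v$. The lift dies in $H^1(F,\bH)$ by the Hasse principle for $\bH$, so it comes from a point $y$.
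\end{proof}

\subsection{Boxes}
A \emph{box} in $F\otimes\R$ is a product of intervals and discs, one for each archimedean place. The number of points of a residue class modulo an ideal $\fr n$ in a box of volume $X$ is
\begin{equation}\label{box}
c_FY+O\big(1+Y^{1-1/[F:\Q]}\big),\qquad Y=X/\Nm\fr n .
\end{equation}
This is uniform in the shape of the box, because multiplication by an element of $F^\times$ makes the radii comparable and moves $\fr n$ into a finite set. A box centred at $0$ contains $O(X)$ non-zero integers.

\section{Short conjugators in $G$}\label{sec:G}

\begin{proof}[Proof of Theorem \ref{ambient}]
View $a$ and $b$ as integer matrices, and apply Lemma \ref{small} to the set $\{g\in G: gag^{-1}b^{-1}\in G_c\}$ with $r=\ell(a)+\ell(b)$.
\end{proof}

For real hyperbolic $a$, let $\MIN(a)$ be the union of the geodesics it translates. As in \cite{Sale}, the point is to bound the distance to this set.

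\begin{lemma}\label{min}
We have $d(o,\MIN(a))\ll1+d(o,ao)+\log(1/\epsilon(a))$.
\end{lemma}

\begin{proof}
Let $o'$ be the point of $\MIN(a)$ nearest to $o$. Work in the adjoint representation, with the inner product given by $o'$ and with Hilbert--Schmidt norms. Then $a=m\exp H$, where $H$ is symmetric and $m$ is orthogonal and commutes with $H$. So $a$ is a normal matrix. Also $o=\exp(Y)o'$, where $Y$ is symmetric and orthogonal to the centraliser of $H$. Hence $Y=a^{-1}Wa-W$ for some $W$ with $\|W\|\le2\|Y\|/\epsilon(a)$.

We may assume $Y\neq0$. Since $\tr Y=0$, there is a gap of size $c\|Y\|$ in its spectrum, with $c>0$ fixed. The spectral projection $P$ onto the part above the gap has $\tr(PY)\gg\|Y\|$. Put $D=1+d(o,ao)$. Both $\|e^{-Y}ae^Y\|$ and $\|a^{-1}\|$ are at most $e^{O(D)}$. The first bound gives $\|(1-P)aP\|\le e^{O(D)-c\|Y\|}$. Normality gives $\|Pa(1-P)\|=\|(1-P)aP\|$. Therefore
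$$\|Y\|\ll\tr(PY)=\tr\big((aPa^{-1}-P)W\big)\le e^{O(D)-c\|Y\|}\,\|Y\|/\epsilon(a),$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyperbolic}]
Any conjugator maps $\MIN(a)$ onto $\MIN(b)$, and the centraliser of $a$ is transitive on $\MIN(a)$. So some conjugator $g$ matches the points of these sets nearest to $o$. Then $d(o,go)\le d(o,\MIN(a))+d(o,\MIN(b))$, and Lemma \ref{min} applies.
\end{proof}

\begin{remark}
Let $a=\exp H$ with $H$ bounded, let $\lambda$ be a root with $\lambda(H)=\epsilon(a)$, and let $Y_\lambda$ be a unit root vector. Put $u=\exp(Y_\lambda/\epsilon(a))$. Then $b=uau^{-1}$ is bounded. Every conjugator is $g=uz$, where $z$ centralises $H$ and so is the block diagonal part of $g$. Thus $\ell(g)\gg\ell(u)\gg\log(1/\epsilon(a))$.

Even for a fixed slope, a linear bound needs a lower bound on the translation length, and not merely on $d(o,ao)$ and $d(o,bo)$. Indeed, take $H$ regular diagonal and $u,u'$ non-conjugate upper unitriangular matrices in $\SL_3(\R)$. Then $e^{tH}u$ and $e^{tH}u'$ are conjugate for $t>0$, but their conjugators leave every compact set as $t\to0$.
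\end{remark}

\section{An exponential upper bound in $\Gamma$}\label{sec:upper}

Let $a,b,\delta\in\Gamma$ with $\delta a\delta^{-1}=b$, and put $r=\ell(a)+\ell(b)$. Let $Z$ be the identity component of the centraliser of $a$ in $\bG(\R)$. The coset $\delta Z$ is a component of the set of real conjugators. So by Lemma \ref{small}, $\delta=g_0z$ with $z\in Z$ and $g_0$ an $r$--small matrix. Call a Euclidean lattice \emph{thick} if its non-zero vectors have length at least $e^{-O(r)}$.

\begin{prop}\label{path}
There is a path $z_t$ in $Z$ from $1$ to $z$ such that every $z_t\Z^N$ is thick.
\end{prop}

\begin{proof}
\emph{Step 1: passing to a reductive group.}
The Lie algebra $\fr z$ of $Z$ is defined over $\Q$. Filter $\Q^N$ by the powers of the radical of the associative algebra which $\fr z$ generates, and refine by isotypic components. This gives a $Z$--invariant rational flag $(V_i)$ in which each $\bar V_i=V_i/V_{i-1}$ is a sum of isomorphic simple modules. The construction involves boundedly many steps of linear algebra and the factorisation of a polynomial of bounded degree. So each $V_i$ has an $r$--small basis.

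The rational subspace $\delta V_i$ has the same real span as $g_0V_i$, so its Pl\"ucker coordinates are $r$--small too. Hence $V_i\cap\Z^N$ and $z(V_i\cap\Z^N)=g_0^{-1}(\delta V_i\cap\Z^N)$ both have covolume $e^{O(r)}$. Let $\Lambda_i\subset\bar V_i$ be the image of $V_i\cap\Z^N$. Since $\Z^N$ and $z\Z^N=g_0^{-1}\Z^N$ are thick, all their sublattices have covolume at least $e^{-O(r)}$. Applying this to sublattices spanned by $V_{i-1}\cap\Z^N$ and one more vector shows that $\Lambda_i$ and $z\Lambda_i$ are thick in the quotient metric. Moreover
\begin{equation}\label{det}
\big|\log|\det(g|\bar V_i)|\big|\ll r\quad\text{for all }i
\end{equation}
holds for $g=z$.

Let $L$ be the image of $Z$ acting on $\bigoplus\bar V_i\otimes\R$. It is reductive, and the kernel is a connected unipotent group. So any path in $L$ from $1$ to the image of $z$ lifts, after reparametrisation, to a path from $1$ to $z$. A lattice is thick if all its graded pieces are. It therefore suffices to find a path in $L$ along which each $g\Lambda_i$ is thick.

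By Mostow's theorem \cite[Theorem 3.7]{PR} there is an inner product for which $\fr l=\mathrm{Lie}\,L$ is closed under adjoints. By Lemma \ref{small} we may take it to be $r$--small, so using it changes lengths by factors $e^{O(r)}$ only. The lattice $\fr l_\Z$ of elements of $\fr l$ preserving $\bigoplus\Lambda_i$ has covolume at most $e^{O(r)}$.

\emph{Step 2: a gradient flow.}
Put $\phi(s)=\max\{0,(Ns)^{-1}-1\}^3$, and define a $C^2$ function on $L$ by
$$\Phi(g)=\sum_{0\neq Y\in g\fr l_\Z g^{-1}}\phi(\|Y\|^2).$$
For the right-invariant metric its gradient is $\nabla\Phi=2\sum\phi'(\|Y\|^2)[Y,Y^*]$, which lies in $[\fr l,\fr l]$. Any product of the $Y$ contributing to this sum has integer trace of absolute value less than $1$. So these $Y$ generate a nilpotent algebra, and are strictly upper triangular in some orthonormal basis. In this basis $D=\mathrm{diag}(N,\dots,1)$ satisfies $\langle D,[Y,Y^*]\rangle=\langle[D,Y],Y\rangle\geq\|Y\|^2$. As $-s\phi'(s)\geq\phi(s)$, we get $\|\nabla\Phi\|\gg\Phi$.

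The flow of $-\nabla\Phi/(1+\|\nabla\Phi\|^2)^{1/2}$ is complete and preserves the determinants in \eqref{det}. Along it $\Phi$ decreases to $0$, uniformly on compact sets of starting points. The polar decomposition of $z$ gives a path from $1$ to $z$ satisfying \eqref{det}. Flow this path until $\Phi\le1$ on it, and attach the flow lines of its endpoints. On the resulting path \eqref{det} holds and $\Phi\le\max\{1,\Phi(1),\Phi(z)\}$.

A thick lattice of covolume at most $e^{O(r)}$ has a basis of vectors of length $e^{O(r)}$, so its lattice of endomorphisms is thick. Hence $\Phi(1),\Phi(z)\le e^{O(r)}$.

\emph{Step 3: the path is thick.}
Let $g$ lie on the path. Then $g\fr l_\Z g^{-1}$ is thick and has the same covolume as $\fr l_\Z$. So it has a basis $gY_jg^{-1}$ of vectors of length $e^{O(r)}$. Let $0\neq v\in\Lambda_i$, and let $W$ be the submodule it generates. Then $W$ has a basis in $\Lambda_i$ obtained by applying words of length less than $N$ in the $Y_j$ to $v$. Comparing the volumes spanned by this basis and by its image under $g$ gives
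$$e^{-O(r)}|\det(g|W)|\le\big(e^{O(r)}\|gv\|\big)^{\dim W}.$$
As $\bar V_i$ is isotypic, $|\det(g|W)|=|\det(g|\bar V_i)|^{\dim W/\dim\bar V_i}$. By \eqref{det}, $\|gv\|\geq e^{-O(r)}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Choose $1=z_0,\dots,z_m=z$ on the path with $z_{j+1}z_j^{-1}$ bounded. By Lemma \ref{reduce}, $z_j=\omega_j\delta_j$ with $\delta_j\in\Gamma$ and $\ell(\omega_j)\ll r$. We may take $\delta_0=1$ and $\delta_m=\delta$. The elements $a_j=\delta_ja\delta_j^{-1}=\omega_j^{-1}a\omega_j$ run from $a$ to $b$ and have word length $O(r)$. Consecutive ones are conjugate by $\delta_{j+1}\delta_j^{-1}=\omega_{j+1}^{-1}z_{j+1}z_j^{-1}\omega_j$, which also has word length $O(r)$. After we delete the stretches between repeated terms, at most $e^{O(r)}$ terms remain. Multiplying the remaining conjugators gives one of length at most $e^{O(r)}$.
\end{proof}

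\section{From units to long conjugators}\label{sec:criterion}

\subsection{Reduction to type $A$}
The \emph{total rank} of a group over a number field is the sum of its ranks at the archimedean places.

\begin{lemma}\label{typeA}
There are a number field $F$, a simply connected $F$--group $\bH$ of some type $A_{n-1}$ and of total rank at least $2$, and a $\Q$--homomorphism $\rho:\mathrm{Res}_{F/\Q}\bH\to\bG$ with finite kernel.
\end{lemma}

\begin{proof}
Write the simply connected cover of $\bG$ as $\mathrm{Res}_{F/\Q}\bH$ with $\bH$ absolutely almost simple. If $\bH$ is not of type $A$, we find a proper almost $F$--simple subgroup of total rank at least $2$, and iterate. The rank condition holds if the subgroup has rank at least $\min\{2,\mathrm{rank}_{F_v}\bH\}$ at each archimedean place $v$.

\emph{Type $B_m$, $m\geq2$, and type $D_m$, $m\geq5$.} Restrict the defining quadratic or skew-hermitian form to a subspace, chosen by weak approximation to have suitable signatures. In type $D_m$ we get a subgroup of type $D_4$. (Note that $\mathrm{SO}^*(8)$ has rank $2$.) In type $B_m$ take a $4$--dimensional subspace whose discriminant is a non-square at some finite place. Its spin group is then almost $F$--simple.

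\emph{Type $C_m$, $m\geq3$.} The group preserves a diagonal hermitian form over a quaternion algebra. If the algebra splits at an archimedean place, pass to a subgroup of type $C_2=B_2$. Otherwise use the same form over a quadratic subfield. This replaces each $\mathrm{Sp}(m-j,j)$ by $\SU(m-j,j)$.

\emph{Type $G_2$.} Take the stabiliser of an invertible octonion of trace zero whose square is positive at the split real places. It has type $A_2$, and is $\SL_3(\R)$ at those places.

\emph{Types $F_4,E_6,E_7,E_8$.} The subsystem subgroups of types $B_4$, $A_5A_1$, $D_6A_1$, $D_8$ respectively are self-normalising and form one conjugacy class $\bY$. By Theorem \ref{hasse}, one of them is defined over $F$ and has prescribed conjugacy classes at the real places. Berger's list \cite{Ber} allows the following largest factors in the non-compact real forms:
\begin{align*}
F_{4(4)},F_{4(-20)}&:\ \fr{so}(5,4),\ \fr{so}(8,1);\\
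E_{6(6)},E_{6(2)},E_{6(-14)},E_{6(-26)}&:\ \fr{sl}_6(\R),\ \fr{su}(3,3),\ \fr{su}(4,2),\ \fr{sl}_3(\mathbb H);\\
E_{7(7)},E_{7(-5)},E_{7(-25)}&:\ \fr{so}(6,6),\ \fr{so}(8,4),\ \fr{so}(10,2);\\
E_{8(8)},E_{8(-24)}&:\ \fr{so}(8,8),\ \fr{so}(12,4).
\end{align*}

\emph{Type $D_4$.} Let $\bY$ be the class of involutions with centraliser of type $4A_1$, and let $\mathbf Z$ be the centre of $\bH$. Then $\bY/\mathbf Z$ is the variety of these centralisers. The fibre of the $\mathbf Z$--torsor $\bY\to\bY/\mathbf Z$ over a subgroup is identified with its set of four simple factors. At each real place choose such a subgroup of full real rank, by splitting the $8$--dimensional quadratic space into two halves.

The group $\mathbf Z$ is a direct factor of $\mathrm{Res}_{F'/F}\mu_2$ for a cubic \'etale algebra $F'$, so $H^1(F,\mathbf Z)$ has weak approximation. Choose a class $\xi$ which agrees with the chosen fibres at the real places, and which is a surjective homomorphism at some finite place split in $F'$. Apply Theorem \ref{hasse} to the twist of $\bY$ by $\xi$. We get an $F$--subgroup of full total rank whose set of factors is the torsor $\xi$. The Galois group is transitive on this set, so the subgroup is almost $F$--simple.
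\end{proof}

\subsection{The criterion}
Fix $\bH$ as in Lemma \ref{typeA}, with $n$ as small as possible. Then $\bH=\SU(A,\tau)$, where $A$ has degree $n$ over a quadratic \'etale $F$--algebra $E$ and $\tau$ is an involution of the second kind. Inner forms correspond to $E=F\times F$.

Fix a finite set $S$ of finite places of $F$. It should contain all places above the primes $p\le N$, all places ramified over $\Q$ or in $E$, and a place split in $E$. Take it so large that, outside $S$, the map $\rho$ is defined integrally and $\bH(O_v)$ is the special unitary group of a unimodular hermitian lattice. We are free to enlarge $S$.

Let $M$ be an \'etale $E$--algebra of degree $n$, with an involution $z\mapsto\bar z$ extending that of $E$. Let $T_M$ be the $F$--torus $\{z: z\bar z=1,\ \Nm_{M/E}z=1\}$, and let $U_M$ be the group of algebraic integers in $T_M(F)$. Embeddings of $M$ in $A$ are always $E$--linear and respect the involutions. They form a homogeneous space of $\bH$ with stabiliser $T_M$. Call $M$ \emph{admissible} if $M_v$ embeds in $A_v$ for all archimedean $v$ and all $v\in S$, and $T_M$ is anisotropic at some $v_0\in S$.

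\begin{lemma}\label{local}
Let $v\notin S$. Suppose $M=E[x]$, where $x\bar x=1$ and $x$ is integral at $v$. Then $M_v$ embeds in $A_v$ so that $x$ preserves the unimodular lattice.
\end{lemma}

\begin{proof}
The ring $O_{E_v}[x]$ is stable under the involution, and its dual is free of rank one over it. By unramified descent the dual has a generator $\lambda$ commuting with the involution. Then $\lambda(y\bar z)$ is a unimodular hermitian form on this ring. All such forms of rank $n$ are isometric.
\end{proof}

Call $\gamma\in T_M(F)$ \emph{generic} if no ratio of two distinct weights of $\rho$ is a root of unity at $\gamma$. Generic elements are regular, and their non-trivial powers are generic. The roots of unity that can occur have bounded order. So genericity is the non-vanishing of a fixed non-zero polynomial in the $\Q$--coordinates of the characteristic polynomial of $\gamma$.

Our families of elements $\gamma$ will be parametrised by an $F$--vector space which maps dominantly to the space of characteristic polynomials of $\bH$. As $S$ contains all places above $2$, any non-empty $S$--adically open set of parameters contains a smaller one on which $\gamma$ is generic.

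\begin{prop}\label{criterion}
Let $M$ be admissible and let $\gamma,\eta\in U_M$. Suppose $\gamma$ is generic and all its complex conjugates have absolute value at most $e^h$, where $h\geq1$. Let $\fr p\notin S$ be a prime with $F_{\fr p}=\Q_p$ which splits completely in $M$, and let $\alpha$ be a root of $T_M$ over $\Q_p$. Suppose that $\alpha(\gamma)\equiv1\pmod{p^l}$ and that $\alpha(\eta)$ has order $\Omega$ modulo $p^l$. Then
$$\Omega\le C\big(h+\CLF_\Gamma(Ch)\big)^C,$$
where $C$ depends only on $\Gamma$, $\rho$ and $S$.
\end{prop}

\begin{proof}
\emph{Step 1: placing the torus.}
At $\fr p$, embed $T_M$ in $\SL_n(\Q_p)$ as $w^{-1}Dw$. Here $D$ is the diagonal torus, and $w$ is the elementary matrix with entry $p^{-l}$ in position $\alpha$. The congruence on $\alpha(\gamma)$ makes $\gamma$ integral. At the other places outside $S$ use Lemma \ref{local}. For $v\in S$, the group $\bH(F_v)$ has finitely many classes of maximal compact subgroups. So under any embedding a fixed power of $\gamma$ is conjugate into $\bH(O_v)$.

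Theorem \ref{hasse} and strong approximation now give an embedding $T_M\le\bH$ over $F$ under which a fixed power of $\gamma$ lies in $\bH(O_F)$. After a change of basis of $\Z_p^n$, it has the stated form at $\fr p$. Replace $\gamma$ by a further fixed power, so that it lies in $\Gamma_H=\bH(O_F)\cap\rho^{-1}(\Gamma)$. From now on we omit $\rho$ from the notation.

\emph{Step 2: a character of the centraliser.}
Let $\tilde M\subset\overline{\Q}_p$ be the splitting field of $\mathrm{Res}_{F/\Q}T_M$; it has bounded degree. Decompose $\tilde M^N=\bigoplus V_i$ into weight spaces for the coroot $\alpha^\vee$, and let $j\geq1$ be the top weight. Since $\gamma$ is generic, any $m\in\SL_N(\Q)$ commuting with it preserves each $V_i$. Put
$$\chi(m)=\det(m|V_j)/\det(m|V_{-j})\in\tilde M .$$
The reflection in $\alpha$ shows that $\chi(\eta)=\alpha(\eta)^{j\dim V_j}$. This has order at least $\Omega/N^2$ modulo $p^l$.

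If $m\in\SL_N(\Z)$, then $\chi(m)$ is a unit, and we claim that $\chi(m)\equiv1\pmod{p^l}$. Write $w=\exp(p^{-l}\mathsf e)$, with $\mathsf e$ the standard root vector. The matrix $m'=wmw^{-1}$ preserves the grading of $\Q_p^N$ by the coroot of $D$, and this grading is defined over $\Z_p$. The components of degrees $0$ and $2$ of the integral matrix $m=w^{-1}m'w$ are $m'$ and $p^{-l}[m',\mathsf e]$. So $m'\in\SL_N(\Z_p)$ commutes with $\mathsf e$ modulo $p^l$. As $p>N$, the map $\mathsf e^j$ is an isomorphism between the parts of $\Z_p^N$ of degrees $-j$ and $j$. The claim follows.

\emph{Step 3: many short conjugates.}
Choose $g\in\bH(F\otimes\R)$ conjugating $T_M$ to one of finitely many fixed Cartan subgroups. Then $\ell(g\gamma g^{-1})\ll h$. As $\gamma$ is regular and $T_M$ is anisotropic, $\gamma$ lies in no proper rational parabolic subgroup. Lemma \ref{reduce} gives $g\eta^i=\omega_i\delta_i$ for every $i$, with $\delta_i\in\Gamma_H$ and $\ell(\omega_i)\ll h$. Hence the elements
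$$\gamma_i=\delta_i\gamma\delta_i^{-1}=\omega_i^{-1}g\gamma g^{-1}\omega_i$$
are conjugate in $\Gamma$ and have word length $O(h)$.

Let $x_i\in\Gamma$ be a shortest element with $x_i\gamma_0x_i^{-1}=\gamma_i$. Then $m_i=\delta_i^{-1}x_i\delta_0$ is integral and commutes with $\gamma$, and $g\eta^im_ig^{-1}=\omega_ix_i\omega_0^{-1}$. Every Galois conjugate of the unit $\chi(\eta^im_i)$ is a ratio of products of eigenvalues of this matrix. So this unit has logarithmic height $O(h')$, where $h'=h+\CLF_\Gamma(Ch)$. By Step 2 we obtain at least $\Omega/N^2$ distinct units in this way.

A field of bounded degree contains only $O(1)$ units whose logarithmic embeddings lie in any given unit ball, since their ratios have bounded degree and height. It therefore contains $O(h'^{\,O(1)})$ units of height $O(h')$.
\end{proof}

The lower bound in Theorem \ref{main} now follows once we prove:
\begin{equation}\tag{$*$}\label{goal}
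\text{\emph{for all large $k$, Proposition \ref{criterion} applies with $h\ll k$ and $\Omega\gg2^k$.}}
\end{equation}

\section{Tori with two explicit units}\label{sec:family}

Here we prove \eqref{goal} when $n\geq4$, and when $n=3$ and $E=F\times F$.

\subsection{A base point}
Choose $u_0\in E^\times$ which has valuations $(1,0)$ at each split place in $S$, is close to $1$ at the other places in $S$, and has signs $(-,+)$ at each real place split in $E$. By Dirichlet's theorem for ray classes, we may assume that outside $S$ it is a unit, except for valuations $(1,0)$ at one split place. Add this place to $S$. Put $u=u_0/\bar u_0$ and $M_0=E[x]/(x^n-u)$, with $\bar x=x^{-1}$.

The algebra $M_0$ is admissible. At split places in $S$ the polynomial is Eisenstein, so $M_0$ embeds and its torus is anisotropic. At the other places in $S$ it has a root of norm one in $E_v$. Scaling a hermitian form on that factor realises both discriminants, so again $M_0$ embeds. At real places split in $E$ there are no real roots. At the other real places all roots lie on the unit circle.

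We claim that $\bH$ is not $\SL_m(\mathbb H)$ at any real place, where $n=2m\geq4$. Suppose otherwise. Embed $M_0$ in $A$ using Lemma \ref{local} and Theorem \ref{hasse}. The centraliser of $x^m$ gives a group of type $A_{m-1}$ over a quadratic extension of $F$. It is $\SL_m(\C)$ above each real place split in $E$. At the other real places we may distribute the signs of the hermitian form among the roots as we please, and so keep every non-compact place non-compact. If $m\geq3$ the new group has total rank at least $2$. If $m=2$ this is still true, because $\SL_2(\mathbb H)$ has rank one and so $\bH$ has a second non-compact place. This contradicts the minimality of $n$.

\subsection{The family}
Let $n\geq4$. The parameters are $a\in O_E$ and a polynomial $g\in O_E[x]$ of degree at most $n-4$ with $x^{n-4}\bar g(1/x)=-\bar ug(x)$. These $g$ form an $O_F$--lattice of rank $n-3$. Put
$$y=x^{n-2}+(1-\bar ax)g(x),\qquad f=x(x-a)y-u(1-\bar ax),\qquad M=E[x]/(f).$$
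Then $f$ is monic of degree $n$ and $x^n\bar f(1/x)=-\bar uf(x)$. So $\bar x=x^{-1}$ defines an involution of $M$. In $M$ we have
$$y\bar y=x^{2-n}y\big(1-\bar ux(x-a)g\big)=x^{2-n}\big(y-(1-\bar ax)g\big)=1.$$
When $n=3$ and $E=F\times F$, work in the first factor and take $a,g\in O_F$, $y=x+g$ and $f=x(x-a)y-u$. Let $M$ be the product of two copies of $F[x]/(f)$, exchanged by the involution, and read $x,y$ as $(x,x^{-1}),(y,y^{-1})$.

In both cases the parameters map dominantly to the monic polynomials with constant term $-u$. For $n\geq4$ this is because the derivative at the origin is $-ax^{n-1}+x^2g+u\bar ax$. Restrict $(a,g)$ to a fixed residue class, modulo an ideal supported on $S$, on which $M_v\cong M_{0,v}$ for $v\in S$ and $x^n/\Nm x$ is generic. Such a class exists by Krasner's lemma. The elements $x^n/\Nm x$ and $y^n/\Nm y$ then lie in $U_M$. Indeed, $T_M$ is compact at the split places in $S$, and $x,y$ are units at all other finite places.

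\subsection{Choosing the prime}
Work over $\overline\Q$. Let $x_i$ be the roots of $f$ and put $y_i=y(x_i)$. At the origin, number the roots so that $x_1^2\neq x_2^2$. There $\partial x_i/\partial a=1/n$, so the derivative of $x_1/x_2$ with respect to $a$ is non-zero. The function $y_i/x_i^{n-2}$ has derivative $0$ with respect to $a$, and derivative $x_i^2/u$ with respect to the constant term of $g$. Hence the map $(x_1/x_2,\,y_1/y_2)$ to $\mathbb G_m^2$ is dominant.

So there is an algebraic parameter at which $f$ is separable, $x_1/x_2$ is a root of unity of some order $m$, and $y_1/y_2$ is an integer $b>1$. Fix a large prime $p$ which splits completely in a number field containing all these data. This yields a prime $\fr p$ of $F$ and a $\fr p$--adically integral parameter.

Require $(a,g)$ to be congruent to this parameter modulo $\fr p^k$. Put $\gamma=(x^n/\Nm x)^m$ and $\eta=y^n/\Nm y$. By Hensel's lemma, $\fr p$ splits completely in $M$, and some root $\alpha$ has $\alpha(\gamma)\equiv1$ and $\alpha(\eta)\equiv b^n$ modulo $p^k$. The order of $b^n$ modulo $p^k$ is $\gg p^k$. It remains to find $(a,g)$ of size $p^{O(k)}$ in the prescribed class such that $M$ embeds at the archimedean places.

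\subsection{The archimedean places}
Only the real places with $E_v=\C$ impose a condition. There $\bH(F_v)=\SU(n-j,j)$ with $j\le n/2$, and $M_v$ embeds if $f$ has at least $n-2j$ roots on the unit circle. For $|x|=1$,
\begin{equation}\label{circle}
\frac{f(x)}{\sqrt{-u}\,x^{n/2}\,|x-a|}=2\cos\varphi(x)+|x-a|\,\hat g(x),
\end{equation}
where $\varphi=\arg\big(x^{n/2-1}(x-a)/\sqrt{-u}\big)$, and $\hat g=g/(\sqrt{-u}\,x^{n/2-2})$ is real. Put $g_0=x^{n-4}-u$, so that $\hat g_0$ changes sign $n-4$ times. Let $B=p^{C_0k}$, with $C_0$ a large constant. At archimedean places not mentioned below we keep $(a,g)$ in a small fixed neighbourhood of $0$, where the condition holds.

\emph{Case 1: $\bH$ has rank at least $2$ at some place $v_1$.} At $v_1$ let $(a,g)/B$ range over a small fixed ball about $(1,g_0)$; for $n=3$ any ball will do. If $v_1$ imposes a condition, it is met, because \eqref{circle} changes sign at least $n-4$ times. By \eqref{box}, the region contains a point of the prescribed class.

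\emph{Case 2: otherwise.} Now $n\geq4$, $E$ is a field, and $\bH$ is $\SU(n-1,1)$ at two places $v_1,v_2$. Choose a non-square $\beta\in E$ with $\beta\bar\beta=1$, and $\zeta\in\C$ with $\zeta^4=\beta$ at $v_2$. There are infinitely many choices, so we may assume $g_0(\zeta)\neq0$ and $\zeta^n\neq-u$. For a small constant $c>0$, require
\begin{align*}
\text{at }v_1:&\quad |a-2B^8|\le B^8, &&\|g\|\le cB^{-8};\\
\text{at }v_2:&\quad a=\zeta(1+s+is'),\ |s|\le B^{-10},\ |s'|\le B^{-5}, &&\|g-B^9g_0\|\le cB^9.
\end{align*}

At $v_1$ the last term of \eqref{circle} is less than $2$ in absolute value, and $\varphi$ increases by $(n-2)\pi$ around the circle. This gives $n-2$ roots.

At $v_2$ there are $n-4$ roots outside a short fixed arc about $\zeta$. At both ends of this arc, \eqref{circle} has the sign of $\hat g_0(\zeta)$. Since $|a|=1+O(B^{-10})$, at the points $x=e^{\pm i\kappa B^{-9}}a/|a|$ we have $e^{i\varphi}\to\pm i\zeta^{n/2}/\sqrt{-u}$ as $B\to\infty$. This limit has non-zero real part. So for a small constant $\kappa$, \eqref{circle} has opposite signs at these two points. This gives two more roots.

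The region for $g$ contains a product of boxes of volume $\gg B$, so it meets the prescribed class. The region for $a$ is a translate of a symmetric convex body $\cl K\subset E\otimes\R$. Suppose $\xi\neq0$ lies in the inverse different of $E$ and $|\mathrm{Tr}(\xi z)|\le\lambda$ for all $z\in\cl K$. Then $\beta\xi^2-\bar\xi^2$ is non-zero, as $\beta$ is not a square. Its absolute value is $O(\lambda^2B^{-16})$ at $v_1$, is $4|\mathrm{Re}(\zeta\xi)\,\mathrm{Im}(\zeta\xi)|\ll\lambda^2B^{15}$ at $v_2$, and is $O(\lambda^2)$ elsewhere. Taking the norm gives $\lambda\gg B^{1/[E:\Q]}$. By the transference theorem \cite[Chapter XI]{Cas}, the covering radius of $O_E$ with respect to $\cl K$ is $O(B^{-1/[E:\Q]})$. So this region too meets the prescribed class when $C_0$ is large. This proves \eqref{goal}.

\section{Groups of type $A_1$}\label{sec:A1}

\subsection{Auxiliary primes}\label{primes}
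This subsection is also used in Section \ref{sec:A2}. Let $K$ be a large integer, independent of $k$. Linnik's theorem for $F$ \cite{Wei} provides, in each narrow ray class modulo $\fr f$, a prime of degree one and norm $O(\Nm\fr f^{\,O(1)})$. Applying it $K$ times gives distinct primes $\fr q_1,\dots,\fr q_K\notin S$ of degree one which split completely in $E$ and in $F(\mu_{2^k})$. Their product $\fr Q$ has norm $Q=2^{O_K(k)}$. A non-square modulo $\fr q_i$ has order divisible by $2^k$.

We count parameters in a box of volume $\asymp X$, where $X$ is a large fixed power of $Q$. In these counts the implied constants do not depend on $K$, and $k$ is large in terms of $K$.

\subsection{Descent}
Let $n=2$, so that $\bH=\SL_1(D)$ for a quaternion algebra $D$. Enlarge $S$ so that the ring $O_S$ of $S$--integers is principal. At most three non-trivial square classes of $F$ become trivial in $F(\mu_{2^\infty})$. For each, put in $S$ an odd place where it is the class of a non-square unit.

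The field $F(\mu_{2^k},\sqrt{O_S^\times})$ is abelian over $F$, with conductor of norm $2^{O(k)}$. So we may choose the $\fr q_i$ so that their Frobenius elements generate its Galois group over $F(\mu_{2^k})$. An $S$--unit which is a square modulo $\fr Q$ is then a square in $F(\mu_{2^k})$.

For $s\in O_F$ let $\gamma+\gamma^{-1}=4s+2$ and $L=F(\gamma)=F(\sqrt{s(s+1)})$. We take $M=L\times L$, so that $U=U_M$ is the group of units of $L$ of relative norm one, and $\alpha(z)=z^2$. Impose the following conditions.
\begin{itemize}
\item $s$ lies in a fixed residue class, modulo an ideal supported on $S$, on which $\gamma$ is generic and $s$ has valuation $1$ at each $v\in S$.
\item $s\equiv-1/2\pmod{\fr Q}$.
\item $s$ lies in the box of volume $X$ given by $-1<s<0$ at the real places ramified in $D$, and by $|s-2B|<B$ at the other archimedean places.
\end{itemize}
Then $L$ is ramified at every place in $S$, and $M$ is admissible. Each $\fr q_i$ splits in $L$, and $\gamma^4\equiv1\pmod{\fr Q}$. The rank of $U$ is the total rank of $\bH$, so $|U/U^2|\geq8$.

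Call $s$ \emph{bad} if every element of $U$ is a square modulo $\fr Q$. If some $s$ is not bad, then \eqref{goal} follows by using $\gamma^2$, a suitable $\fr p=\fr q_i$, and $l=1$.

The quadratic characters modulo the $\fr q_i$ define a homomorphism $\psi$ on the ideals of $O_S$ prime to $\fr Q$. It takes values in the quotient of $\{\pm1\}^K$ by the image of $O_S^\times$, a group of order $\gg2^K$.

\begin{lemma}\label{genus}
If $s$ is bad, there are ideals $\fr a_1\mid s$ and $\fr a_2\mid s+1$ of $O_S$, not both trivial and of norm $O(X^{1/2})$, with $\psi(\fr a_1)=\psi(\fr a_2)$.
\end{lemma}

\begin{proof}
Let $\sigma$ generate $\mathrm{Gal}(L/F)$. Write $\eta\in U$ as $z/\sigma z$, and send it to $c=z\,\sigma z$ modulo squares. Since $\eta=z^2/c$, this embeds $U/U^2$ in $F^\times/F^{\times2}$. The same identity shows that $c$ has even valuation at primes unramified in $L$, and is a square at each $\fr q_i$. The images of $\gamma$ and $-\gamma$ are $s+1$ and $-s$.

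Choose $c$ in the image but outside the subgroup generated by these two classes. Represent it as $c_1c_2$, with $c_1\mid s$ and $c_2\mid s+1$ in $O_S$. Multiplication by $-s$ or $s+1$ replaces $c_i$ by the complementary divisor, so we may assume that $\fr a_i=c_iO_S$ has norm $O(X^{1/2})$. If both ideals were trivial, $c$ would be a square in $F(\mu_{2^k})$. It would then be a non-square unit at an odd place ramified in $L$, which is impossible for a norm.
\end{proof}

\subsection{The sieve}
By \eqref{box} and the fundamental lemma of the sieve \cite[Chapter 6]{FI}, there is $\theta>0$ with the following property. Suppose $Y=X/\Nm\fr n$ is large and $z\le Y^\theta$. Count the $s$ in a box of volume $X$ and in a class modulo $\fr n$ for which $s(s+1)$ has no prime factor $\fr p\nmid2\fr n$ of norm less than $z$. Their number is $\asymp Y\prod(1-2/\Nm\fr p)$, the product being over those primes. The same holds for $s$ alone, with factors $1-1/\Nm\fr p$.

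Put $z=X^{\theta/4}$; we may assume $z>Q^3$. Call an ideal of $O_S$ \emph{rough} if all its prime factors have norm at least $z$. The number of $s$ satisfying our conditions, with $s(s+1)$ rough, is $\asymp\cl N=X/(Q\log^2X)$.

For $z\le y\ll X$ and any value $\psi_0$, we have
\begin{equation}\label{rough}
\sum_{\fr a\text{ rough},\ y\le\Nm\fr a<2y,\ \psi(\fr a)=\psi_0}\frac1{\Nm\fr a}\ll\frac{2^{-K}}{\log X}.
\end{equation}
Indeed, each such $\fr a$ has a generator in $O_F$ lying in a fixed box of volume $\asymp y$. This generator lies in one of $O(2^{-K}Q)$ classes modulo $\fr Q$. Sieving each class up to $z^{\theta/2}$ gives \eqref{rough}.

Fix a small $\varepsilon>0$, and count the bad $s$ with $s(s+1)$ rough using Lemma \ref{genus}. A given rough ideal $\fr a$ of norm $O(X^{1/2})$ divides $s$ or $s+1$ for $O(\cl N/\Nm\fr a)$ of them. So by \eqref{rough}, those for which some $\Nm\fr a_i$ exceeds $X^{1/2-\varepsilon}$ number $O(\varepsilon\cl N)$.

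For each remaining pair $(\fr a_1,\fr a_2)$ we can sieve up to $X^{\theta\varepsilon}$, provided $X\geq Q^{2/\varepsilon}$. This leaves $O(\varepsilon^{-2}\cl N/\Nm(\fr a_1\fr a_2))$ values of $s$. By \eqref{rough}, the sum over the non-trivial pairs with $\psi(\fr a_1)=\psi(\fr a_2)$ is $O(\varepsilon^{-2}2^{-K}\cl N)$.

The proportion of bad $s$ is therefore $O(\varepsilon+\varepsilon^{-2}2^{-K})$. Choose $\varepsilon$ small and then $K$ large. Some $s$ is not bad, and \eqref{goal} follows.

\section{Outer forms of type $A_2$}\label{sec:A2}

In the remaining case $n=3$ and $E$ is a field. For $t\in O_E$ put
$$f=x^3-tx^2+\bar tx-1,\qquad M=E[x]/(f),\qquad \bar x=x^{-1}.$$
Then $\gamma=x$ lies in $U=U_M$. The discriminant $\Delta=t^2\bar t^2-4(t^3+\bar t^3)+18t\bar t-27$ lies in $O_F$. It is a squarefree polynomial, so the condition $\fr p^2\mid\Delta$ has density $O(\Nm\fr p^{-2})$. Enlarge $S$ so that these densities have sum less than $1/2$ over $\fr p\notin S$. Arrange also that $O_S$ is principal, and that the elements $c$ in \eqref{siegel} for the lattice $\SL_3(O_F)$ lie in $\SL_3(O_S)$. Take $\fr Q$ as in Section \ref{primes}.

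For an embedding $w:E\to\C$, put $B_w=1$ if $\bH$ is compact at the place below $w$, and $B_w=B$ otherwise. Put $R=\prod_wB_w$, and choose $B$ so that $X=R^3$. Impose the following conditions, where $\delta>0$ is a small constant.
\begin{itemize}
\item $t$ lies in a fixed residue class, modulo an ideal supported on $S$, on which $\gamma$ is generic. At each $v\in S$ the class is close to the trace of a regular element of an anisotropic maximal torus of $\bH(F_v)$.
\item $t\equiv1\pmod{\fr Q}$.
\item $|w(t)|<1/2$ at the compact places, and $|w(t)-2B^3|<B^3$ for all other $w$.
\item $\fr p^2\nmid\Delta$ whenever $\fr p\notin S$ and $\Nm\fr p\le X^\delta$.
\end{itemize}
By \eqref{box} there are $\asymp X/Q^2$ such $t$. For each of them $M$ is an admissible field. The torus $T_M$ has the same rank as $\bH$ at every archimedean place, so $U$ has rank at least $2$. Modulo $\fr Q$ we have $f\equiv(x-1)(x^2+1)$, so each $\fr q_i$ splits completely in $M$ and $\gamma^4\equiv1$.

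Call $t$ \emph{bad} if $\alpha(\eta)$ is a square modulo $\fr q_i$ for all $\eta\in U$, all $i$ and all roots $\alpha$. As before, \eqref{goal} holds if some $t$ is not bad. Taking $K$ large, and then $X$ a large power of $Q$, it suffices to prove the following.

\begin{prop}\label{count}
The number of bad $t$ is $O(3^{-K}X/Q^2+Q^{16}X^{1-c})$, for some $c>0$ independent of $K$.
\end{prop}

\subsection{From units to symmetric matrices}
Let $\cl O=O_{E,S}[x]\subset M$. The group $U'=U\cap\cl O$ has finite index in $U$. So for each bad $t$ we can fix $\eta\in U'$ such that neither $\eta$ nor $\eta/\gamma$ is a square in $U'$.

The set $L_\eta=\{z\in M:\bar z=\eta z\}$ is an $F$--form of the $E$--vector space $M$. By a \emph{Gram matrix for $\eta$} we mean
$$W=\big(\mathrm{Tr}_{M/E}(\eta e_ie_j/f'(x))\big)_{ij},$$
where $e_1,e_2,e_3\in L_\eta$ form an $O_{E,S}$--basis of $\cl O$. Recall Euler's formula: if $P$ has degree at most $2$, then $\mathrm{Tr}(P(x)/f'(x))$ is its coefficient of $x^2$. In particular our form is unimodular on $\cl O$.

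Since $\overline{f'(x)}=f'(x)/x$, the matrix $\bar W$ is obtained by inserting a factor $x$ in the trace. So $W^{-1}\bar W$ is the matrix of $x$. Thus $W$ determines $t$, and $\det W\in F$. The same identity shows that the dual basis lies in $L_{\eta/\gamma}$, and that $\bar W^{-1}$ is a Gram matrix for $\eta/\gamma$.

Write $g\cdot W=gWg^{\mathsf T}$. Let $\cl B$ be the set of symmetric matrices over $E\otimes\R$ whose entries are $O(B_w)$ at each $w$. The constant here may be increased a bounded number of times. For $y\in E$ write $|y|=|\Nm_{E/\Q}y|$.

\begin{lemma}\label{gram}
There is a fixed finite set $\cl D$ of $S$--units such that each $\eta$ has an integral Gram matrix $W$ with $\det W\in\cl D$. Moreover $W\in g\cdot\cl B$ for some $g\in\SL_3(F\otimes\R)$.
\end{lemma}

\begin{proof}
As $\Delta$ has bounded valuations on $S$, a fixed $S$--unit $\nu\in O_F$ multiplies $\eta^{\pm1}$ into $O_E[x]$. The lattice $L_\eta\cap O_E[x]$ contains $\nu(z+\bar\eta\bar z)$ for all $z\in O_E[x]$. So its $O_E$--span has bounded index in $O_E[x]$, supported on $S$. As $O_S$ is principal, it has a free $O_F$--sublattice with the same property. Multiply a basis of this by $\nu$. Then $W$ is integral and $\det W$ generates one of finitely many ideals. Scaling $e_1$ by a unit of $O_F$ puts $\det W$ in a finite set.

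Fix $w$, lying over a place $v$ of $F$. The space $L_\eta\otimes F_v$ is free of rank one over $L_1\otimes F_v$, which is a product of copies of $\R$ and $\C$. In the resulting coordinates the forms $W$ and $\bar W$ are $\sum s_jz_j^2$ and $\sum s_jx_jz_j^2$, where the $x_j$ are the roots of $f$. Normalising the volume, we have $|s_1s_2s_3|_\C\asymp1$. The three numbers $\max\{|s_j|_\C,|s_jx_j|_\C\}$ have product $O(B_w^3)$, and they agree for complex conjugate coordinates. A scaling of determinant one makes them all equal, and hence $O(B_w)$.
\end{proof}

Let $\cl W$ be the set of all Gram matrices for the chosen elements $\eta$ which have determinant in $\cl D$ and denominators dividing a suitable fixed $S$--unit.

\begin{lemma}\label{reducible}
Let $W\in\cl W$ and $V=W^{-1}$.
\begin{enumerate}
\item If $W_{11}=0$, then $|W_{12}\bar W_{13}-\bar W_{12}W_{13}|\gg X^\delta$.
\item If $V_{33}=0$, then $|V_{13}\bar V_{23}-\bar V_{13}V_{23}|\gg X^\delta$.
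\end{enumerate}
\end{lemma}

\begin{proof}
If $W_{11}=\bar W_{11}=0$, Euler's formula shows that $\eta e_1^2$ is a scalar $b$. Both $b$ and $\Nm_{M/E}e_1$ lie in $F$. Taking norms gives $b=\kappa^2$, where $\kappa=\Nm_{M/E}(e_1)/b$. Then $e_1/\kappa$ lies in $U$ and has square $\eta^{-1}$. By the choice of $\eta$, it is not in $\cl O$. So some $\fr p\notin S$ divides $\kappa$, and $\cl O$ is not maximal at $\fr p$. Hence $\fr p^2\mid\Delta$, and $\Nm\fr p>X^\delta$. On the other hand
$$\kappa^2=\mathrm{Tr}\big(x^2\eta e_1^2/f'(x)\big)=(\bar WW^{-1}\bar W)_{11}=-(W_{12}\bar W_{13}-\bar W_{12}W_{13})^2/\det W.$$
This proves (1). For (2), apply the same argument to $\bar V$ and $\eta/\gamma$.
\end{proof}

By Lemma \ref{gram}, each bad $t$ gives its own $\SL_3(O_F)$--orbit of matrices $W$. Their stabilisers have order at most $4$, and the set of $g\in\SL_3(F\otimes\R)$ with $W\in g\cdot\cl B$ has measure $\gg1$. Unfolding, and covering $\SL_3(O_F)\backslash\SL_3(F\otimes\R)$ by Siegel sets, we obtain
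\begin{equation}\label{average}
\#\{\text{bad }t\}\ll\int\#(\cl W\cap a\cdot\cl B)\,\frac{a_1}{a_3}\,d^\times a .
\end{equation}
Here $a=\mathrm{diag}(a_1,a_2,a_3)^{1/[E:\Q]}$, with $0<a_1\le a_2\le a_3$ real and $a_1a_2a_3=1$.

For $W\in a\cdot\cl B$, the entry $W_{ij}$ lies in a box of volume $\asymp Ra_ia_j$ centred at $0$. By Lemma \ref{reducible}, $W_{11}$ and $W_{12}$ are not both zero. So the integrand vanishes unless $a_3\ll R$, and the range of integration has $d^\times a$--measure $O(\log^2X)$.

\subsection{The main body}

\begin{lemma}\label{body}
There is $\delta_1>0$ such that, if $a_3/a_1\le X^{\delta_1}$, then
$$\#(\cl W\cap a\cdot\cl B)\ll3^{-K}X/Q^2+Q^{16}X^{1-\delta_1}.$$
\end{lemma}

\begin{proof}
Let $q=\Nm\fr q_i$. Modulo $\fr q_i$, a matrix $W\in\cl W$ is a pair of ternary forms over $\mathbb F_q$, namely $\sum\eta_jz_j^2/f'(x_j)$ and $\sum x_j\eta_jz_j^2/f'(x_j)$. As $t$ is bad and $\eta_1\eta_2\eta_3=1$, every $\eta_j$ is a square. So, for a given determinant, the pair lies in a single $\SL_3(\mathbb F_q)$--orbit, of size at most $q^8/4$. There are $(q^5-q^2)^2$ pairs of that determinant, and $\SL_3(O_E/\fr q_i)$ permutes them transitively. Our orbit makes up a proportion at most $1/(3q^2)$ of them.

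Put $\Lambda=\SL_3(O_E)$ and $\cl G=\SL_3(E\otimes\R)$. The set $\cl W$ lies in a fixed finite union of orbits $\Lambda\cdot W_0$, and we treat one of them. By the above, the $\lambda\in\Lambda$ with $\lambda\cdot W_0\in\cl W$ lie in a union $\Sigma$ of at most $Q^{16}$ cosets of the congruence subgroup $\Lambda(\fr Q)$. This union has density at most $3^{-K}Q^{-2}$.

Let $\cl P\subset\cl G$ be the set of matrices of norm $O(B_w^{1/2})$ at each $w$; it has volume $\asymp X$. Let $\cl H\le\cl G$ be the stabiliser of $W_0$. By orthogonal or unitary diagonalisation, $\cl B\cap\cl G\cdot W_0\subset\cl P\cdot W_0$. Enlarging $\cl P$ slightly and unfolding, we see that the count is
\begin{equation}\label{unfold}
\ll\int_{(\Lambda\cap\cl H)\backslash\cl H}\#(\Sigma\cap a\cl Ph^{-1})\,dh .
\end{equation}
We claim that for some $\kappa>0$ and every $\lambda_0\in\Lambda$,
\begin{align}
\#(\Lambda\cap a\cl Ph^{-1})&\ll\|a\|^{O(1)}X,\label{trivial}\\
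\#(\Lambda(\fr Q)\lambda_0\cap a\cl Ph^{-1})&\ll X/[\Lambda:\Lambda(\fr Q)]+(\|a\|\|h\|)^{O(1)}X^{1-\kappa}.\label{gap}
\end{align}
Let $\cl U$ be a fixed compact symmetric neighbourhood of $1$ in $\cl G$. The sets $\cl Ua^{-1}\lambda h$, for $\lambda\in\Lambda$, overlap with multiplicity $O(\|a\|^{O(1)})$. This gives \eqref{trivial}.

Let $\phi_g$ be the sum of the $\Lambda(\fr Q)$--translates of the indicator function of $g\,\cl U$. The left side of \eqref{gap} is $\ll\int_{\cl U\cl P\cl U}\langle b\phi_{\lambda_0h},\phi_a\rangle\,db$, computed in $L^2(\Lambda(\fr Q)\backslash\cl G)$. The two functions have norms $O(\|h\|^{O(1)})$ and $O(\|a\|^{O(1)})$. Their constant parts give the first term of \eqref{gap}. On the complement of the constants no simple factor of $\cl G$ fixes a non-zero vector, because the lattice is irreducible. In every such unitary representation of a product of copies of $\SL_3(\R)$ and $\SL_3(\C)$, integration over a set of volume $\asymp X$ has operator norm $O(X^{1-\kappa})$, uniformly \cite{Nev,GN}. This proves \eqref{gap}.

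By reduction theory, the quotient in \eqref{unfold} is covered by a set of finite measure in which $\{\|h\|>T\}$ has measure $O(T^{-c'})$ for some $c'>0$. Use \eqref{gap} when $\|h\|\le X^{\delta_2}$, and \eqref{trivial} otherwise. Choosing $\delta_2$ small, and then $\delta_1$ much smaller, proves the lemma.
\end{proof}

\subsection{The cusp}
We write $\lesssim$ for an inequality up to a factor $X^{o(1)}$. All elements below have bounded denominators and size $X^{O(1)}$. So a non-zero element has $\lesssim1$ factorisations into two such elements, and $\sum1/|y|\lesssim1$ over the non-zero ones.

\begin{lemma}\label{cusp}
For every $a$ in \eqref{average},
$$\frac{a_1}{a_3}\,\#(\cl W\cap a\cdot\cl B)\lesssim\frac{a_1}{a_3}X+X^{1-\delta/2}.$$
\end{lemma}

\begin{proof}
Clear denominators and fix $\det W$. Let $W'$ be the upper left $2\times2$ block of $W$, and put $m=\det W'$.

\emph{Case 1: $W_{11}\neq0$ and $m\neq0$.} All the boxes have volume $\gg1$. Fix $W'$, and put $v=(W_{13},W_{23})^{\mathsf T}$ and $y=\adj(W')v$. Block inversion gives
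$$yy^{\mathsf T}\equiv-\det W\,\adj(W')\pmod m.$$
The ideal generated by the entries of $W'$ divides $\det W$. So $y$ is determined up to sign at each prime factor of $m$ not dividing $2\det W$, and up to $O(1)$ choices at the others. Hence there are $\lesssim1$ possibilities for $y$ modulo $m$, and so for $v$ modulo $W'O_E^2$.

The columns of $W'$ lie in a bounded dilate of the region containing $v$, which has volume $\asymp R^2a_3$. So there are $\lesssim R^2a_3/|m|$ choices of $v$, and these determine $W_{33}$. For given $m$ there are $\lesssim Ra_1a_2$ blocks $W'$: choose $W_{12}$ and factorise $m+W_{12}^2$, or choose $W_{11}$ if $W_{22}=0$. Summing over $m$ gives $\lesssim R^3=X$ matrices.

\emph{Case 2: $W_{11}=0$.} By Lemma \ref{reducible}, $W_{12}W_{13}\neq0$ and $R^2a_1\gg X^\delta$. Hence $a_2\le a_1^{-1/2}\ll RX^{-\delta/2}$. We have
$$\det W=-W_{12}^2W_{33}+2W_{12}W_{13}W_{23}-W_{13}^2W_{22}.$$
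Given $W_{12}$ and $W_{13}$, this confines $W_{22}$ to $O(1)$ classes modulo $W_{12}$, and $W_{33}$ to $O(1)$ classes modulo $W_{13}$. It then determines $W_{23}$. So the count is
$$\ll\sum\frac{Ra_2^2}{|W_{12}|}\cdot\frac{Ra_3^2}{|W_{13}|}\lesssim R^2a_1^{-2}.$$
Multiplying by $a_1/a_3$ gives $R^2a_2\ll X^{1-\delta/2}$.

\emph{Case 3: $m=0$.} Put $V=W^{-1}$, so that $V_{33}=0$. The block $W'$ is determined by $V_{13}$ and $V_{23}$; in particular $W_{11}=-V_{23}^2\det W$ and $W_{22}=-V_{13}^2\det W$. So $V_{13}$ and $V_{23}$ lie in boxes of volumes $O(R^{1/2}a_2)$ and $O(R^{1/2}a_1)$. By Lemma \ref{reducible} both are non-zero, and $Ra_2^2\geq Ra_1a_2\gg X^\delta$.

Now $V_{13}W_{13}+V_{23}W_{23}=1$. There are $O(R^{3/2})$ choices of $(V_{13},W_{13})$. Each leaves $\lesssim1$ choices of $(V_{23},W_{23})$ with $W_{23}\neq0$. The solutions with $W_{23}=0$ number $\lesssim R^{1/2}$. There are $O(Ra_3^2)$ choices of $W_{33}$, so the count is $\lesssim R^{5/2}a_3^2$. Multiplying by $a_1/a_3$ gives $R^{5/2}/a_2\ll X^{1-\delta/2}$.
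\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
In \eqref{average}, use Lemma \ref{body} where $a_3/a_1\le X^{\delta_1}$, noting that $\int(a_1/a_3)\,d^\times a$ is finite. Use Lemma \ref{cusp} on the rest of the range.
\end{proof}

We have now proved \eqref{goal} for every $\bH$. By Proposition \ref{criterion} there are $c,C>0$ with $\CLF_\Gamma(Ck)\geq e^{ck}$ for all large $k$. As $\CLF_\Gamma$ is non-decreasing, this completes the proof of Theorem \ref{main}.

\begin{thebibliography}{BSW22}

\bibitem[BPR06]{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem[Ber57]{Ber} M. Berger, Les espaces sym\'etriques noncompacts, \emph{Ann. Sci. \'Ecole Norm. Sup.} 74 (1957).

\bibitem[Bha05]{Bha} M. Bhargava, The density of discriminants of quartic rings and fields, \emph{Ann. of Math.} 162 (2005).

\bibitem[BSW22]{BSW} M. Bhargava, A. Shankar and X. Wang, Squarefree values of polynomial discriminants I, \emph{Invent. Math.} 228 (2022).

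\bibitem[Bor93]{Bor} M. Borovoi, Abelianization of the second nonabelian Galois cohomology, \emph{Duke Math. J.} 72 (1993).

\bibitem[BH99]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BR25]{BR} M. R. Bridson and T. R. Riley, Groups with fast-growing conjugator length functions, arXiv:2512.23674.

\bibitem[BRS26]{BRS} M. R. Bridson, T. R. Riley and A. W. Sale, Conjugator length in finitely presented groups, arXiv:2607.20401.

\bibitem[Cas59]{Cas} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem[DGL26]{DGL} N.-T. Dang, N. Gargava and J. Li, Density of shapes of periodic tori in arbitrary rank, arXiv:2611.39831.

\bibitem[FI10]{FI} J. Friedlander and H. Iwaniec, \emph{Opera de cribro}, Amer. Math. Soc., 2010.

\bibitem[Gel11]{Gel} T. Gelander, Volume versus rank of lattices, \emph{J. Reine Angew. Math.} 661 (2011).

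\bibitem[GN12]{GN} A. Gorodnik and A. Nevo, Counting lattice points, \emph{J. Reine Angew. Math.} 663 (2012).

\bibitem[GS80]{GS} F. Grunewald and D. Segal, Some general algorithms. I: Arithmetic groups, \emph{Ann. of Math.} 112 (1980).

\bibitem[Kot86]{Kot} R. Kottwitz, Stable trace formula: elliptic singular terms, \emph{Math. Ann.} 275 (1986).

\bibitem[LMR00]{LMR} A. Lubotzky, S. Mozes and M. S. Raghunathan, The word and Riemannian metrics on lattices of semisimple groups, \emph{Publ. Math. IH\'ES} 91 (2000).

\bibitem[Mar91]{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[MST18]{MST} A. Mohammadi, A. Salehi Golsefidy and F. Thilmany, Diameter of homogeneous spaces: an effective account, arXiv:1811.06253.

\bibitem[Nev98]{Nev} A. Nevo, Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups, \emph{Math. Res. Lett.} 5 (1998).

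\bibitem[PR94]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Sal14]{Sale} A. W. Sale, Bounded conjugators for real hyperbolic and unipotent elements in semisimple Lie groups, \emph{J. Lie Theory} 24 (2014), 259--305. Theorem numbers refer to arXiv:1211.3151.

\bibitem[SSS23]{SSS} A. Shankar, A. Siad and A. A. Swaminathan, Counting integral points on symmetric varieties with applications to arithmetic statistics, arXiv:2304.01050.

\bibitem[Tao13]{Tao} J. Tao, Linearly bounded conjugator property for mapping class groups, \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem[Wei83]{Wei} A. Weiss, The least prime ideal, \emph{J. Reine Angew. Math.} 338 (1983).

\end{thebibliography}

\end{document}
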